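\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cD}{\mathcal{D}}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Surface diffusion flows out of conical singularities]{Surface diffusion flows out of conical singularities and through pinch-off}
\author{Claude}
\date{Autonomous unpublished manuscript}

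\begin{abstract}
We consider the surface diffusion flow $V=-\Delta H$ for hypersurfaces in $\R^{n+1}$, $n\ge2$, with conical points. We prove that every circular cone, however sharp, is the initial value of a smooth embedded self-similar solution. Such solutions have been computed since the work of Nichols and Mullins (1965) on the blunting of metal tips, but their existence was known only for nearly flat cones. We further prove that the flow can be started from any closed hypersurface whose singularities approach circular cones at a power rate, with no smallness or symmetry assumption. As an application, we obtain a flow of closed embedded surfaces in $\R^3$ in which one sphere splits into two, and which is smooth except at a single point of space-time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Blunting of a conical tip}
We consider the surface diffusion flow
\begin{equation}\label{SD}
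V=-\Delta H
\end{equation}
for a family of hypersurfaces $\Gamma_t$ in $\R^{n+1}$, $n\ge2$. Here $V$ is the velocity in the direction of a unit normal $\nu$, and $\Delta$ is the Laplace--Beltrami operator. The mean curvature is normalized by $\Delta X=H\nu$, where $X$ is the position vector. The equation does not depend on the sign of $\nu$, and it is invariant under $(X,t)\mapsto(RX,R^4t)$. The family $\Gamma_t=t^{1/4}\Sigma$ is a solution if and only if
\begin{equation}\label{EXP}
-\Delta H=\tfrac14X\cdot\nu\quad\text{on }\Sigma.
\end{equation}
Such a $\Sigma$ is called an \textit{expander}.

The law \eqref{SD} was introduced by Mullins \cite{Mu} for the surface of a heated solid. Two of its classical applications lead to initial surfaces with conical points.

The first is the blunting of a sharp metal tip, such as a field emitter. The computations of Nichols and Mullins \cite{NM} predicted that a conical tip recedes with a self-similar shape if its half-angle exceeds about $3^\circ$, and that a more slender tip sheds a drop. Lamstaes and Eggers \cite{LE} later solved \eqref{EXP} numerically. They found profiles for half-angles ranging from nearly $0^\circ$ to $90^\circ$, with strong oscillations near the tip when the cone is slender.

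The second is the breakup of a wire. Wong, Miksis, Voorhees and Davis \cite{WMVD} and Bernoff, Bertozzi and Witelski \cite{BBW} found numerically that a neck closes in a self-similar way and leaves a double cone of half-angle $46.04^\circ$. Recently Wheeler \cite{W} constructed the shrinking profile rigorously, as well as closed embedded surfaces which pinch in this way in finite time. His solutions are defined up to the singular time. To go on, one has to start the flow from two conical points of slope close to one.

The available existence theory does not reach such data. Local well-posedness holds in classes of surfaces which are at least $C^1$, see \cite{EMS,LSS}. Koch and Lamm \cite{KL} treated entire graphs with a small Lipschitz constant, and thus obtained expanders for cones close to a hyperplane. Du and Yip \cite{DY} proved the stability of these expanders. Giga, G\"o{\ss}wein and Katayama \cite{GGK} showed that they also describe the large time behavior of small solutions to the exponential surface diffusion flow. For the grooving problem in a half space, self-similar solutions were constructed in \cite{AG,AK} for small contact angles, and in \cite{GK2} for data close to the plane with the prescribed contact angle. All of these self-similar solutions are perturbations of a flat state. To our knowledge, it has remained open whether \eqref{EXP} is solvable for a given circular cone that is not nearly flat, and whether a smooth solution can be continued smoothly beyond a pinch-off.

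In this paper we solve the first problem for all angles and all $n\ge 2$. We then use the expanders to start the flow from closed surfaces with conical points, and to construct solutions which pass through a pinch-off.

\begin{Remark}
For second order flows, the use of expanders to resolve conical singularities is well established. See \cite{AIC,CDS} for the mean curvature flow and \cite{GS} for the Ricci flow. The maximum principle and the stability of the expander are important tools in \cite{CDS,GS}. There is no maximum principle for \eqref{SD}, and in view of \cite{NM} one should not expect the expanders of slender cones to be stable.
\end{Remark}

\subsection{Main results}
For $\alpha\in(0,\pi/2)$ we parametrize the circular cone of half-angle $\alpha$ and its unit normal by
\[
c_\alpha(x)=(x\sin\alpha,\,|x|\cos\alpha),\qquad
\nu_\alpha(x)=\Bigl(-\frac{x}{|x|}\cos\alpha,\,\sin\alpha\Bigr),\qquad x\in\R^n.
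\]
The first result gives an expander for each of these cones.

\begin{Theorem}\label{TA}
Let $n\ge2$ and $\alpha\in(0,\pi/2)$. There is a smooth rotationally symmetric embedding $\Xi_\alpha:\R^n\to\R^{n+1}$ whose image $\Sigma_\alpha$ solves \eqref{EXP} and has the following properties.
\begin{enumerate}
\item[(i)] For large $|x|$ we have $\Xi_\alpha(x)=c_\alpha(x)+w(|x|)\nu_\alpha(x)$, where
\begin{equation}\label{wdecay}
|w^{(j)}(\xi)|\le C_j\xi^{-3-j}\quad\text{for all }j\ge0.
\end{equation}
\item[(ii)] The tip is $\Xi_\alpha(0)=(0,a)$ with $a>0$. Both $X_{n+1}$ and $|X|$ increase strictly along each meridian.
\end{enumerate}
\end{Theorem}

Thus $Z_\alpha(x,t):=t^{1/4}\Xi_\alpha(t^{-1/4}x)$ parametrizes a solution of \eqref{SD} with initial value $c_\alpha$. The second result concerns closed surfaces.

\begin{Definition}\label{defcone}
Let $M$ be a closed oriented $n$-manifold, not necessarily connected, and let $K\subset M$ be finite. A continuous map $F_0:M\to\R^{n+1}$ is an \textit{immersion with conical points} $K$ if it is a smooth immersion on $M\setminus K$ and the following holds. For each $p\in K$ there are a chart $x$ centered at $p$, an angle $\alpha\in(0,\pi/2)$ and $\gamma>0$ such that, after a rigid motion of $\R^{n+1}$,
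\begin{equation}\label{conical}
|\nabla^j(F_0-c_\alpha)(x)|\le C_j|x|^{1+\gamma-j}\quad\text{for all $j\ge0$ and small $x\neq0$}.
\end{equation}
\end{Definition}

\begin{Theorem}\label{TB}
Let $n\ge2$ and let $F_0$ be an immersion with conical points $K$. Then there are $T>0$, $b>1$ and a continuous map $F:M\times[0,T]\to\R^{n+1}$ with $F(\cdot,0)=F_0$ such that the following hold.
\begin{enumerate}
\item[(i)] $F$ is smooth outside $K\times\{0\}$. For $t>0$ the maps $F(\cdot,t)$ are immersions which move by \eqref{SD}.
\item[(ii)] Near each conical point, in the coordinates of \eqref{conical},
\[
|\partial_t^i\nabla^j(F-Z_\alpha)(x,t)|\le C_{ij}(|x|+t^{1/4})^{b-j-4i}\quad\text{for all }i,j\ge0.
\]
In particular, $t^{-1/4}F(t^{1/4}\,\cdot\,,t)\to\Xi_\alpha$ in $C^\infty_{\rm loc}(\R^n)$ as $t\downarrow0$.
\item[(iii)] Suppose that $F_0$ is injective, except possibly for pairs of conical points whose cones have a common vertex and opposite axes. Then $F(\cdot,t)$ is an embedding for $0<t\le T$.
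\end{enumerate}
\end{Theorem}

The third result gives a solution which changes its topology. Let $\Sigma_*\subset\R^3$ be Wheeler's shrinking profile, and let $\alpha_*\approx46.04^\circ$ be the half-angle of its asymptotic double cone (see Proposition~\ref{shrinker}).

\begin{Theorem}\label{TC}
There are $T>0$ and compact sets $\Gamma_t\subset\R^3$, $|t|\le T$, with the following properties.
\begin{enumerate}
\item[(i)] For $t<0$, $\Gamma_t$ is a smooth embedded sphere. For $t>0$, it is the union of two disjoint smooth embedded spheres.
\item[(ii)] Away from the point $(X,t)=(0,0)$, the family is a smooth solution of \eqref{SD}, also across $t=0$.
\item[(iii)] The surfaces $|t|^{-1/4}\Gamma_t$ converge locally smoothly to $\Sigma_*$ as $t\uparrow0$, and to $\Sigma_{\alpha_*}\cup(-\Sigma_{\alpha_*})$ as $t\downarrow0$.
\end{enumerate}
There is also a family satisfying {\rm(ii)} and {\rm(iii)} which is an embedded torus for $t<0$ and an embedded sphere for $t>0$.
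\end{Theorem}

The key idea for Theorems~\ref{TB} and~\ref{TC} is taken from \cite{GGK}. The problem studied there is scale invariant only in the limit $t\to\infty$. The authors measure a solution by its H\"older norms on the slabs $t/2<s<t$, rescaled to unit size and weighted by a power of $t$. In these norms the terms which break the scaling are smaller by a power of $t$, and Schauder estimates absorb the quasilinear terms of top order.

Our problem is scale invariant in the limit $t\to0$, and we use the same slabs. The difference is that the limit is a large expander instead of a nearly flat graph, so the linearized equation is not close to the biharmonic heat equation. We show that the linear map which carries a solution from one slab to the next has essential spectral radius at most one. Consequently the weighted estimates hold for all but countably many exponents, whether or not the expander is stable. Avoiding exceptional weights is a familiar device for elliptic problems on cones \cite{LM}. Spectral splittings in similarity variables have been used to localize self-similar solutions in, e.g., \cite{JS,W}.

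Theorem~\ref{TA} supplies the limits for this argument, and is proved by shooting from the axis. The main tool is the identity $\Delta(|X|^2/2+2H^2)=n+4|\nabla H|^2$ for expanders. It is due to Rybka and Wheeler \cite{RW} for curves and to Giga and Katayama \cite{GK1} for hypersurfaces, and it served there to prove non-existence. Here it shows that a meridian can lose either monotonicity property in Theorem~\ref{TA}~(ii) only transversally. Meridians which keep both properties obey estimates that are independent of the shooting parameters.

\begin{Remark}
We do not claim uniqueness or stability of the solutions. Theorem~\ref{TA} shows that the critical angle of \cite{NM} is not a threshold for existence; whether it is a threshold for stability is left open.
\end{Remark}

\begin{Remark}
The existence of closed surfaces which pinch as $t\uparrow0$ is Wheeler's theorem \cite[Theorem~1.2]{W}. What is new in Theorem~\ref{TC} is the passage to $t>0$. For this we need the bounds \eqref{conical} on the terminal surface, which are not part of the statement of that theorem. We therefore obtain the incoming solution from our own linear theory, and take only the profile $\Sigma_*$ from \cite{W}. Its construction there is computer-assisted. Theorems~\ref{TA} and~\ref{TB} do not depend on it.
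\end{Remark}

The paper is organized in the following way. Section~2 fixes the function spaces and lists the results that we quote. In Section~3 we solve the profile equation and prove Theorem~\ref{TA}. Section~4 contains the linear estimates and Section~5 the nonlinear ones. Theorems~\ref{TB} and~\ref{TC} are proved in Section~6.

\section{Preliminaries}
We fix $\mu\in(0,1)$ and a smooth function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

\subsection{Weighted parabolic H\"older spaces}
Let $d\ge1$. Let $I=[0,\infty)$ (the \textit{forward case}) or $I=(-\infty,0]$ (the \textit{backward case}). In both cases equations are solved in the direction of increasing $t$. We put
\[
\D:=(\R^d\times I)\setminus\{(0,0)\},\qquad \ell(x,t):=(|x|^4+|t|)^{1/4}.
\]
Then $\ell(y-y')$ is a metric. Smoothness on $\D$ always includes smoothness up to $t=0$.

\begin{Definition}
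For $b\in\R$ and functions on $\D$, or on a subset of $\D$, we set
\begin{align*}
\|g\|_{\cY^b}&:=\sup_y\ell(y)^{-b}|g(y)|+\sup_{0<\ell(y-y')\le\ell(y)/2}\ell(y)^{\mu-b}\frac{|g(y)-g(y')|}{\ell(y-y')^\mu},\\
\|f\|_{\cX^b}&:=\|\partial_tf\|_{\cY^{b-4}}+\sum_{j=0}^4\|\nabla^jf\|_{\cY^{b-j}}.
\end{align*}
We write $f=\cO(\ell^b)$ if $f$ is smooth and $|\partial_t^i\nabla^jf|\le C_{ij}\ell^{b-j-4i}$ for all $i,j\ge0$. We call $f$ \textit{homogeneous of degree} $b$ if $f(Rx,R^4t)=R^bf(x,t)$ for all $R>0$.
\end{Definition}

Both norms are invariant under $f\mapsto R^{-b}f(Rx,R^4t)$, and multiplication is bounded from $\cY^b\times\cY^{b'}$ to $\cY^{b+b'}$. A smooth function on $\D$ which is homogeneous of degree $b$ is $\cO(\ell^b)$. A function $g$ on $\D\cap\{|t|\le T\}$ can be extended to $\D$ by
\begin{equation}\label{ext}
g(x,t):=\chi\Bigl(\frac{|t|}{|x|^4+T}\Bigr)\,g(x,T\operatorname{sgn}t)\quad\text{for }|t|\ge T.
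\end{equation}
This extension is bounded in $\cY^b$ uniformly in $T$, because $\ell(x,t)$ and $\ell(x,T)$ are comparable on the support of \eqref{ext}.

Omitting the weights gives the usual spaces $C^{\mu,\mu/4}$ and $C^{4+\mu,1+\mu/4}$ of bounded functions. Let $f$ be defined on a closed manifold for $t_0\le t\le t_0+T$, where $T\le1$, and let $f(\cdot,t_0)=0$. Interpolating $f(\cdot,t)-f(\cdot,t')$ between $C^0$ and $C^4$, we get
\begin{equation}\label{lower}
\sum_{j\le3}\|\nabla^jf\|_{C^{\mu,\mu/4}}\le CT^{(1-\mu)/4}\|f\|_{C^{4+\mu,1+\mu/4}}.
\end{equation}

\subsection{Parabolic Schauder estimates}
We write linear operators in the form
\begin{equation}\label{P}
P=\partial_t+\sum_{j=0}^4a_j(x,t)\cdot\nabla^j
\end{equation}
with tensors $a_j$. The following facts are classical, see \cite{Sol}, \cite[Chapter~9]{Fr} and \cite[Section~2.3]{GGK}.

\begin{Proposition}\label{Sch}
Let $P$ be given for $t_0\le t\le t_1$ on $\R^d$ or on a closed manifold. Assume that the coefficients are bounded together with all their derivatives, and that $a_4\cdot\xi^{\otimes4}\ge c|\xi|^4$ for some $c>0$.
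\begin{enumerate}
\item[(i)] The map $u\mapsto(Pu,u(\cdot,t_0))$ is an isomorphism from $C^{4+\mu,1+\mu/4}$ onto $C^{\mu,\mu/4}\times C^{4+\mu}$.
\item[(ii)] If $u\in C^{4+\mu,1+\mu/4}$ on $[t_0,t]$, then, with $C$ independent of $t\le t_1$,
\[
\|u(\cdot,t)\|_{L^\infty}\le C\|u(\cdot,t_0)\|_{L^\infty}+C\int_{t_0}^t\|Pu(\cdot,s)\|_{L^\infty}\,ds.
\]
\item[(iii)] Let $\Omega'\Subset\Omega$ be open sets, $t_0<t'<t_1$ and $k\in\Z_{\ge0}$. Let $u$ be continuous on $\Omega\times(t_0,t_1)$, and understand $Pu$ in the sense of distributions. Then
\[
\|u\|_{C^{k+4+\mu,(k+4+\mu)/4}(\Omega'\times(t',t_1))}\le C\bigl(\|u\|_{L^\infty}+\|Pu\|_{C^{k+\mu,(k+\mu)/4}}\bigr),
\]
where the norms on the right are taken over $\Omega\times(t_0,t_1)$. If $u(\cdot,t)\to0$ uniformly as $t\downarrow t_0$, one may take $t'=t_0$.
\end{enumerate}
\end{Proposition}

The last sentence reduces to the interior estimate: subtract the solution of a Cauchy problem with zero initial value and locally the same source, and extend the difference by zero to $t<t_0$.

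\subsection{The shrinking neck}
The next result is used only for Theorem~\ref{TC}. We have rescaled the profile to fit our normalization of \eqref{SD}.

\begin{Proposition}[{\cite[Theorem~1.5]{W}}]\label{shrinker}
There are a smooth even function $U:\R\to(0,\infty)$ and an angle $\alpha_*\in(0,\pi/2)$, with $\tan\alpha_*=1.0370\ldots$, such that the following holds. If $\Sigma_*\subset\R^3$ is the surface of revolution with radius $r=U(z)$, then $|t|^{1/4}\Sigma_*$ solves \eqref{SD} for $t<0$. For every $j\ge0$, the $j$-th derivative of $U(z)-|z|\tan\alpha_*$ is $O(|z|^{-3-j})$ as $|z|\to\infty$.
\end{Proposition}

\section{Solvability of the profile equation}
In this section we prove Theorem~\ref{TA}. We put $N:=n-1\ge1$.

\subsection{The shooting problem}
Let $(r(s),z(s))$ be a meridian parametrized by arc length, with tangent $(\cos\theta,\sin\theta)$ and normal $(-\sin\theta,\cos\theta)$. We set
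\begin{gather*}
\kappa:=\theta',\qquad m:=\frac{\sin\theta}{r},\qquad\rho:=(r^2+z^2)^{1/2},\\
p:=z\cos\theta-r\sin\theta,\qquad q:=r\cos\theta+z\sin\theta.
\end{gather*}
Then $H=\kappa+Nm$, $X\cdot\nu=p$ and $\Delta H=r^{-N}(r^NH')'$. Hence \eqref{EXP} becomes
\begin{equation}\label{ODE}
r'=\cos\theta,\quad z'=\sin\theta,\quad\theta'=H-Nm,\quad r^NH'=J,\quad4J'=-r^Np.
\end{equation}
We impose $(r,z,\theta,H,J)(0)=(0,a,0,h,0)$, where $(a,h)\in[0,\infty)^2$. Direct computation gives
\begin{equation}\label{ids}
\begin{gathered}
p'=-\kappa q,\qquad q'=1+\kappa p,\qquad\rho\rho'=q,\qquad r=q\cos\theta-p\sin\theta,\\
m'=\frac{(\kappa-m)\cos\theta}{r},\qquad\bigl(r^n(\kappa-m)\bigr)'=r^nH'.
\end{gathered}
\end{equation}

Near the axis we use $r$ as the variable. The problem then reads
\begin{equation}\label{axis}
\begin{gathered}
\sin\theta=r^{-N}\int_0^r\xi^NH\,d\xi,\qquad\frac{dz}{dr}=\tan\theta,\\
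\frac{dH}{dr}=-\frac1{4r^N\cos\theta}\int_0^r\xi^N(z-\xi\tan\theta)\,d\xi.
\end{gathered}
\end{equation}
After one more integration, this is solved by the contraction principle for $(z,H)\in C([0,r_0])^2$, with $r_0>0$ locally uniform in $(a,h)$. The functions $z(|x|)$ and $H(|x|)$ are $C^2$, and therefore smooth by elliptic regularity. As $s\to0$,
\begin{equation}\label{start}
\frac\theta r\to\frac hn,\qquad\frac qr\to1+\frac{ah}n,\qquad\text{locally uniformly in }(a,h).
\end{equation}
We continue the solution to the maximal interval $[0,L)$ such that $r>0$ on $(0,L)$. On compact subintervals it depends continuously on $(a,h)$. If $L<\infty$, then $r(s)\to0$ as $s\to L$. Otherwise $r$ would have a positive limit, and \eqref{ODE} would bound $J$, $H$ and $\theta$ in turn. The parameter $(0,0)$ gives the hyperplane.

The next lemma contains the identity of \cite{RW,GK1} in the rotationally symmetric case.

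\begin{Lemma}\label{LE}
Let $\sigma:=(\rho^2+4H^2)^{1/2}$ and $E:=r^N\sigma\sigma'=r^Nq+4HJ$. Then
\begin{equation}\label{E}
E'=r^N(n+4H'^2).
\end{equation}
We have $E\ge r^n$ on $(0,L)$, with strict inequality if $h>0$. Moreover, $\sigma$ increases to $\infty$ as $s\to L$.
\end{Lemma}

\begin{proof}
By \eqref{ids} we have $(r^Nq)'=r^N(n+Hp)$, and by \eqref{ODE} we have $(4HJ)'=r^N(4H'^2-Hp)$. This proves \eqref{E}. It follows that $(E-r^n)'\ge nr^N(1-\cos\theta)$. Together with \eqref{start}, this gives the inequalities for $E$. In particular $\sigma$ is increasing.

Suppose that $\sigma$ is bounded, so that $r$ is bounded too. Fix $s_0\in(0,L)$. Since $\sigma\sigma'\ge E(s_0)r^{-N}$ on $[s_0,L)$, we have $\int_{s_0}^Lr^{-N}ds<\infty$. This forces $L<\infty$. But then $r(s)\le L-s$, and the integral diverges because $N\ge1$.
\end{proof}

We define three subsets of the quadrant $[0,\infty)^2$ by
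\begin{align*}
A_-&:=\{(a,h):\ \theta(s_1)<0\text{ and $q>0$ on $(0,s_1]$, for some }s_1\in(0,L)\},\\
A_+&:=\{(a,h):\ q(s_1)<0\text{ and $\theta>0$ on $(0,s_1]$, for some }s_1\in(0,L)\},\\
\cS&:=[0,\infty)^2\setminus(A_-\cup A_+).
\end{align*}

\begin{Lemma}\label{Lshoot}
\begin{enumerate}
\item[(i)] The sets $A_\pm$ are disjoint and relatively open, and $(a,0)\in A_-$ for all $a>0$.
\item[(ii)] If $(a,h)\in\cS\setminus\{(0,0)\}$, then $0<\theta<\pi$ and $q>0$ on $(0,L)$.
\item[(iii)] If $h>0$, then $(0,h)\notin A_-$. If in addition $(0,h)\in\cS$, then $L<\infty$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Disjointness follows from the definitions. If $h=0<a$, then \eqref{axis} gives $H=-ar^2/(8n)+o(r^2)$. Hence $\theta<0<q$ for small $s$, and $(a,0)\in A_-$. Thus $h>0$ on $A_+$. Openness of both sets now follows from \eqref{start} and continuous dependence.

(ii) By (i) we have $h>0$, so $\theta$ and $q$ are positive for small $s$. Suppose that $\theta q$ has a first zero $s_1\in(0,L)$.

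Assume first that $\theta(s_1)=0$. At $s_1$ we then have $q=r>0$ and $4HJ=E-r^n>0$. Hence $\theta'=H\neq0$ there. So $\theta$ changes sign and $(a,h)\in A_-$, which is excluded.

Therefore $q(s_1)=0<\theta(s_1)$. Since $(a,h)\notin A_+$, we must have $q'(s_1)=0$ and $q''(s_1)\ge0$. By \eqref{ids}, at $s_1$ we have $\kappa p=-1$ and $r=-p\sin\theta$. It follows that $m=\kappa$ and $m'=0$. Consequently $H=n\kappa$, $H'=\kappa'$ and $q''=\kappa'p=-\kappa'/\kappa$. This gives
\[
E=4r^NHH'=-4nr^N\kappa^2q''\le0\quad\text{at }s_1,
\]
contrary to Lemma~\ref{LE}. Hence $\theta,q>0$ on $(0,L)$. Finally, $\theta=\pi$ would imply $q=-r<0$.

(iii) Here $\kappa(0)=h/n$ and $p(0)=0$. Suppose that $q>0$ and $\kappa>0$ on $(0,s_1)$. Then $p<0$ on this interval by \eqref{ids}, and hence $H'>0$ by \eqref{ODE}. The last identity in \eqref{ids} gives $\kappa\ge m$, so that $\kappa\ge H/n\ge h/n$. By continuity, $\kappa\ge h/n$ as long as $q>0$. This shows that $(0,h)\notin A_-$. If $(0,h)\in\cS$, then (ii) gives $L\le n\pi/h$.
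\end{proof}

\subsection{A priori estimates}
In this subsection $(a,h)\in\cS$, and $C$ denotes constants which depend only on $n$. By Lemma~\ref{Lshoot}, $0\le\theta<\pi$, $z\ge0$, and $\rho$ is increasing. We write
\[
r=\rho\sin\phi,\qquad z=\rho\cos\phi,\qquad\phi\in[0,\pi/2],\qquad G:=\int_0^\phi\sin^N\xi\,d\xi.
\]
Since $\rho^2\phi'=p$, we have
\begin{equation}\label{JG}
4J'=-\rho^{n+1}G',\qquad0\le G\le C(r/\rho)^n.
\end{equation}

\begin{Lemma}\label{Lapriori}
On $(0,L)$ we have
\begin{equation}\label{Hest}
|H|+|H'|^{1/2}\le C\bigl(r^{-1}+(1+\rho)^{1/3}\bigr).
\end{equation}
If $\rho(s_0)\ge1$, then
\begin{equation}\label{Gest}
|G(s)-G(s_0)|\le C\rho(s_0)^{-4/3}\quad\text{for all }s\in[s_0,L).
\end{equation}
\end{Lemma}

\begin{proof}
Fix $s_0>0$, and put $r_0=r(s_0)$ and $\lambda=\frac12\min\{r_0,(1+\rho(s_0))^{-1/3}\}$. The solution exists on $[s_0,s_0+\lambda]$. On this interval $r_0/2\le r\le2r_0$ and $|J'|\le Cr_0^N\lambda^{-3}$.

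Since $H=\theta'+Nm$ and $0\le\theta<\pi$, the integral of $H$ over any subinterval is at most $\pi+N$ in absolute value. Hence $|H|\le C/\lambda$ at some point in the first third of the interval and at some point in the last third. Between them there is a point where $|H'|\le C\lambda^{-2}$. The bound for $J'$ now gives $|J|\le Cr_0^N\lambda^{-2}$ on the whole interval. Thus $|H'|\le C\lambda^{-2}$ and $|H|\le C/\lambda$ there, which proves \eqref{Hest}.

Next we claim that
\begin{equation}\label{Jest}
|J|\le C(1+\rho)^{n-1/3}.
\end{equation}
Where $r\ge1$, this follows from \eqref{Hest}. If $r(s)<1$, let $s_1<s$ be the last point with $r=1$, and let $s_1=0$ if there is none. By \eqref{JG}, on $(s_1,s)$ we have
\[
(4J+\rho^{n+1}G)'=(n+1)\rho^nG\rho',\qquad0\le\rho^nG\le C.
\]
As $\rho$ is increasing, we obtain $|J(s)|\le|J(s_1)|+C\rho(s)$, and \eqref{Jest} follows.

Finally, \eqref{JG} gives $(G+4\rho^{-n-1}J)'=-4(n+1)\rho^{-n-2}J\rho'$. Integrating this and using \eqref{Jest}, we obtain \eqref{Gest}.
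\end{proof}

A meridian with parameter in $\cS$ might return to the axis. We do not have to exclude this, because its limiting angle is then zero.

\begin{Lemma}\label{LPhi}
The limit $\Phi(a,h):=\lim_{s\to L}\phi(s)$ exists and is continuous on $\cS$. If $\rho$ is bounded, then $\Phi=0$. Moreover, $\Phi(a,h)\to0$ as $a+h\to\infty$ in $\cS$.
\end{Lemma}

\begin{proof}
Let $s_0\in[0,L)$, and suppose that $\sigma_0:=\sigma(s_0)$ exceeds a large constant depending only on $n$. If $s\ge s_0$ and $\rho(s)\le\sigma_0/2$, then $|H(s)|\ge\sigma_0/3$, since $\sigma$ is increasing. By \eqref{Hest},
\begin{equation}\label{thin}
r(s)\le C/\sigma_0\quad\text{whenever $s\ge s_0$ and $\rho(s)\le\sigma_0/2$}.
\end{equation}
Let $s_0>0$. We use \eqref{JG} and \eqref{thin} while $\rho\le\sigma_0/2$, and \eqref{Gest} afterwards. This gives
\[
|G(s)-G(s_0)|\le C\bigl(\sigma_0\rho(s_0)\bigr)^{-n}+C\sigma_0^{-4/3}\quad\text{for all }s\in[s_0,L).
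\]
By Lemma~\ref{LE}, the right-hand side tends to zero as $s_0\to L$. Since $G$ is a strictly increasing continuous function of $\phi$, the limit $\Phi$ exists. For fixed $s_0$, both $G(s_0)$ and the right-hand side depend continuously on $(a,h)$. Hence $\Phi$ is continuous.

If $\rho$ is bounded, then $|H|\to\infty$. Thus $r\to0$ by \eqref{Hest}, and $\Phi=0$.

For the last assertion we take $s_0=0$, so that $\sigma_0=(a^2+4h^2)^{1/2}$. We may assume that $\rho$ is unbounded. Let $s_1\ge0$ be the first point with $\rho\ge\sigma_0/2$. If $s_1=0$, then $G(s_1)=0$. Otherwise $G(s_1)\le C\sigma_0^{-2n}$ by \eqref{thin}. In both cases \eqref{Gest} gives $\lim_{s\to L}G\le C\sigma_0^{-4/3}$.
\end{proof}

\begin{Lemma}\label{Lonto}
For each $\alpha\in(0,\pi/2)$ there is $(a,h)\in\cS$ with $\Phi(a,h)=\alpha$. For this parameter, $L=\infty$, $\rho\to\infty$ and $a>0$.
\end{Lemma}

\begin{proof}
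Choose $R$ so large that $\Phi\le\alpha/2$ on $\cS\cap\{a+h=R\}$. The set $\cS$ is closed. By Tietze's theorem we extend $\Phi$ continuously, first to the segment $\{a+h=R\}$ with values at most $\alpha/2$, and then to the whole quadrant. Define $\delta:=\pm\operatorname{dist}(\cdot,\cS)$ on $A_\pm$ and $\delta:=0$ on $\cS$. By Lemma~\ref{Lshoot}~(i), $\delta$ is continuous.

We regard $\Phi$ and $\delta$ as functions of $(u,v)\in[0,1]^2$ by setting $(a,h)=Ru(1-v,v)$. Then $\Phi=\pi/2$ for $u=0$, and $\Phi<\alpha$ for $u=1$. By Lemma~\ref{Lshoot}, $\delta\le0$ for $v=0$ and $\delta\ge0$ for $v=1$. The Poincar\'e--Miranda theorem yields a point where $\Phi=\alpha$ and $\delta=0$. This point lies in $\cS\setminus\{(0,0)\}$.

By Lemma~\ref{LPhi}, $\rho\to\infty$, and so $L=\infty$. Lemma~\ref{Lshoot}~(iii) then gives $a>0$.
\end{proof}

\subsection{Behavior at infinity}

\begin{proof}[Proof of Theorem~\ref{TA}]
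We take the meridian from Lemma~\ref{Lonto}. By Lemma~\ref{Lshoot}~(ii), it generates a properly embedded hypersurface with property (ii). It remains to prove \eqref{wdecay}.

We have $r/\rho\to\sin\alpha>0$, and \eqref{Gest} gives $\phi-\alpha=O(\rho^{-4/3})$. Let $\psi:=\theta+\phi-\pi/2$ be the angle between the tangent and the radial direction. Then $q=\rho\cos\psi$, $p=-\rho\sin\psi$ and $|\psi|<\pi/2$. With $\cD:=\rho\,d/ds$ we have
\begin{equation}\label{angles}
\cD\rho=\rho\cos\psi,\qquad\cD\phi=-\sin\psi,\qquad\cD\psi=\rho\kappa-\sin\psi.
\end{equation}

\textit{Step 1: $\psi\to0$.} By \eqref{ODE} and \eqref{Hest},
\[
\psi'=H+O(\rho^{-1}),\qquad H''=\tfrac14\rho\sin\psi+O(\rho^{-1/3}).
\]
Let $s_k\to\infty$ and $\varepsilon_k:=\rho(s_k)^{-1/3}$. By \eqref{Hest}, a subsequence of the functions $\tau\mapsto(\psi,\varepsilon_kH,\varepsilon_k^2H')(s_k+\varepsilon_k\tau)$ converges locally uniformly on $\R$. The limit is a bounded triple $(y,y',y'')$ with
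\[
4y'''=\sin y,\qquad|y|\le\pi/2.
\]
All derivatives of $y$ are bounded, and $(\cos y+4y'y'')'=4y''^2$. Hence $y''\in L^2(\R)$. It follows that $y''$, and then $y'''$, tend to zero at $\pm\infty$. By the equation, so does $y$. The monotone function $\cos y+4y'y''$ therefore tends to $1$ at both ends. Thus $y''\equiv0$ and $y\equiv0$. This proves that $\psi\to0$, and in particular $\rho'\to1$.

\textit{Step 2: decay of the curvature.} Let $\mathbf u:=(\kappa,\rho^{-1/3}H',\rho^{-2/3}p)$. We have
\[
\kappa'=H'-\frac{N(\kappa-m)\cos\theta}r,\qquad H''=-\frac p4-\frac{NH'\cos\theta}r,\qquad p'=-\kappa\rho\cos\psi.
\]
These equations take the form
\begin{equation}\label{hyp}
\rho^{-4/3}\cD\mathbf u=\bigl(A+B_0(\psi)+\rho^{-4/3}B_1(\psi,\phi)\bigr)\mathbf u+\rho^{-7/3}\mathbf g(\psi,\phi).
\end{equation}
Here $A\mathbf u=(u_2,-u_3/4,-u_1)$, the functions $B_0,B_1,\mathbf g$ are smooth near $(\psi,\phi)=(0,\alpha)$, and $B_0(0)=0$. Since $A^3=\frac14\operatorname{id}$, the matrix $A$ has no eigenvalue on the imaginary axis.

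Define $\tau$ by $d\tau=\rho^{1/3}ds$, so that $\rho^{-4/3}\cD=d/d\tau$ and $\tau\sim\frac34\rho^{4/3}$. A linear system with matrix $A+o(1)$ has an exponential dichotomy for large $\tau$ \cite[Lecture~4]{Co}. So if the forcing term is bounded, every solution of polynomial growth is bounded. Applying this to $\rho^{7/3}\mathbf v$, we see that for $\mathbf v$ of polynomial growth
\begin{equation}\label{dich}
\frac{d\mathbf v}{d\tau}=(A+o(1))\mathbf v+O(\rho^{-7/3})\quad\text{implies}\quad\mathbf v=O(\rho^{-7/3}).
\end{equation}

We claim that $\cD^j\mathbf u=O(\rho^{-7/3})$ for all $j\ge0$. For $j=0$ this follows from \eqref{dich}, since $\mathbf u=O(\rho^{1/3})$ by \eqref{Hest}. Assume the claim for all orders less than $j$. By \eqref{angles}, $\cD^i\psi$ and $\cD^i\phi$ are bounded for $i\le j$. Applying $\cD^{j-1}$ to \eqref{hyp} shows that $\mathbf v:=\cD^j\mathbf u$ has polynomial growth. Applying $\cD^j$ shows that $\mathbf v$ solves an equation as in \eqref{dich}. This proves the claim. In particular $d^j\kappa/ds^j=O(\rho^{-7/3-j})$.

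\textit{Step 3: the sharp rate.} By Step~1, $\theta\to\pi/2-\alpha$. Hence the end of the meridian is the normal graph of a function $w(\xi)$ over the generator of the cone, where $\xi$ is the distance from the vertex. We have $w=\rho\sin(\alpha-\phi)=O(\xi^{-1/3})$, and Step~2 gives $w^{(j)}=O(\xi^{-1/3-j})$ for $j\ge1$. Therefore the $j$-th derivatives in $\xi$ of $H$ and $\Delta H$ are $O(\xi^{-1-j})$ and $O(\xi^{-3-j})$ respectively. Since $p=(w-\xi w')(1+w'^2)^{-1/2}$, equation \eqref{EXP} reads
\[
(w/\xi)'=4\xi^{-2}(1+w'^2)^{1/2}\Delta H.
\]
Integrating from infinity and then differentiating, we obtain \eqref{wdecay}.

Finally, we extend the map $\xi\mapsto s$ from large $\xi$ to a diffeomorphism of $[0,\infty)$ which is the identity near $0$. Then $\Xi_\alpha(x):=(r(s)x/|x|,z(s))$ with $s=s(|x|)$ has all the stated properties.
\end{proof}

\section{Weighted estimates for a homogeneous parabolic operator}
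In this section $P$ is an operator of the form \eqref{P} on $\D$, in the forward or in the backward case. We assume that
\begin{itemize}
\item[(H)] each $a_j$ is smooth on $\D$ and homogeneous of degree $j-4$, and $a_4\cdot\xi^{\otimes4}>0$ for $\xi\neq0$.
\end{itemize}
Since $\{\ell=1\}$ is compact, the parabolicity is uniform. The coefficients are bounded with all derivatives wherever $\ell$ is bounded below. No smallness is assumed.

We cut $\D$ into dyadic slabs as in \cite{GGK}. In the forward case let $\lambda:=2$ and $t_k:=\lambda^k$. In the backward case let $\lambda:=1/2$ and $t_k:=-\lambda^k$. In both cases $t_k$ increases with $k\in\Z$. For $\varphi\in B:=C^{4+\mu}(\R^d)$, let $u$ solve $Pu=0$ with $u(\cdot,t_0)=\varphi$, and put
\[
S\varphi:=u(\lambda^{1/4}\,\cdot\,,t_1).
\]
By Proposition~\ref{Sch}~(i), $S$ is a bounded operator on $B$. By homogeneity, $S^k\varphi=u(\lambda^{k/4}\,\cdot\,,t_k)$ for $k\ge1$.

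\begin{Lemma}\label{Lspec}
Under {\rm(H)}, the spectrum of $S$ is discrete in $\{\zeta\in\mathbb C:|\zeta|>1\}$.
\end{Lemma}

\begin{proof}
We claim that there is a constant $C_0$, independent of $k\ge1$, such that
\begin{equation}\label{far}
\limsup_{|y|\to\infty}\ \sup_{\|\varphi\|_B\le1}\ \sum_{j\le5}|\nabla^jS^k\varphi(y)|\le C_0.
\end{equation}
Fix $k$, and let $\|\varphi_i\|_B\le1$, $|y_i|\to\infty$ and $y_i/|y_i|\to\omega$. Let $u_i$ be the corresponding solutions, translated in space by $\lambda^{k/4}y_i$. They are bounded in $C^{4+\mu,1+\mu/4}(\R^d\times[t_0,t_k])$. By Proposition~\ref{Sch}~(iii), a subsequence converges locally uniformly, and locally smoothly for $t>t_0$, to a bounded function $u_\infty$. By (H),
\[
\partial_tu_\infty+a_4(\omega,0)\cdot\nabla^4u_\infty=0,\qquad|u_\infty(\cdot,t_0)|\le1.
\]
By uniqueness, $u_\infty$ is the convolution of its initial value with the fundamental solution of this constant coefficient equation. Hence $|\nabla^ju_\infty(\cdot,t_k)|\le C(t_k-t_0)^{-j/4}$ for $j\le5$, with $C$ independent of $\omega$ and $k$. Since $t_k-t_0\ge\lambda^k/2$, we obtain \eqref{far}.

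By \eqref{far}, the norm of $(1-\chi(|x|/R))S^k$ on $B$ is bounded independently of $k$, provided that $R=R(k)$ is large. The operator $\chi(|x|/R)S^k$ is compact, by Proposition~\ref{Sch}~(iii) and the Arzel\`a--Ascoli theorem. So the powers of $S$ are bounded modulo compact operators, and $\zeta-S$ is a Fredholm operator for $|\zeta|>1$. It is invertible for large $|\zeta|$. The analytic Fredholm theorem completes the proof.
\end{proof}

\begin{Theorem}\label{Tlin}
Assume {\rm(H)}. For every $b\in(1,2)$ outside a countable set, there is a bounded linear map $\cG:\cY^{b-4}(\D)\to\cX^b(\D)$ with $P\cG=\operatorname{id}$. In the forward case, $\cG g$ vanishes at $t=0$.
\end{Theorem}

\begin{proof}
Let $b_0:=1$ in the forward case and $b_0:=2$ in the backward case. Put $\beta:=(b-b_0)/4$. Then $0<\beta<1/4$ in the first case and $-1/4<\beta<0$ in the second. In both cases $\Lambda:=\lambda^\beta>1$.

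The conjugated operator $P':=\ell^{-b_0}P\ell^{b_0}$ again satisfies (H). Let $S$ be the operator associated with $P'$. By Lemma~\ref{Lspec}, the circle $|\zeta|=\Lambda$ misses the spectrum of $S$ for all but countably many $b$. We fix such a $b$. It suffices to construct, linearly in $h$, a solution of $P'u=h$ with $\|u\|_{\cX^{4\beta}}\le C\|h\|_{\cY^{4\beta-4}}$. Indeed, we can then take $h=\ell^{-b_0}g$ and $\cG g:=\ell^{b_0}u$. Let $\|h\|_{\cY^{4\beta-4}}\le1$.

\textit{Step 1: solving slab by slab.} For $t\in[t_0,t_1]$ we write
\[
u_k(x,t):=u(\lambda^{k/4}x,\lambda^kt),\qquad h_k(x,t):=\lambda^kh(\lambda^{k/4}x,\lambda^kt).
\]
Since $\beta<1$, we have $\|h_k\|_{C^{\mu,\mu/4}}\le C\Lambda^k$. We need
\[
P'u_k=h_k,\qquad u_{k+1}(\cdot,t_0)=u_k(\lambda^{1/4}\,\cdot\,,t_1).
\]
For the initial values $\varphi_k:=u_k(\cdot,t_0)$, this means
\begin{equation}\label{rec}
\varphi_{k+1}=S\varphi_k+\vartheta_k\quad(k\in\Z).
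\end{equation}
Here $\vartheta_k$ is the rescaled final value of the solution with source $h_k$ and zero initial value, so that $\|\vartheta_k\|_B\le C\Lambda^k$.

Let $\Pi$ be the spectral projection of $S$ for $\{|\zeta|>\Lambda\}$. It is a real operator, and $S$ is invertible on its range. There are $\Lambda_-<\Lambda<\Lambda_+$ such that $\|S^k(1-\Pi)\|\le C\Lambda_-^k$ and $\|S^{-k}\Pi\|\le C\Lambda_+^{-k}$ for $k\ge0$. Hence
\[
\varphi_k:=\sum_{j<k}S^{k-1-j}(1-\Pi)\vartheta_j-\sum_{j\ge k}S^{k-1-j}\Pi\vartheta_j
\]
solves \eqref{rec} and satisfies $\|\varphi_k\|_B\le C\Lambda^k$. We obtain a solution of $P'u=h$ for $t\neq0$ with
\begin{equation}\label{slab}
\|u_k\|_{C^{4+\mu,1+\mu/4}(\R^d\times[t_0,t_1])}\le C|t_k|^\beta\quad(k\in\Z).
\end{equation}

\textit{Step 2: estimates up to $t=0$.} For $R>0$ let $v(x,t):=R^{-4\beta}u(Rx,R^4t)$. Then, uniformly in $R$,
\begin{equation}\label{vest}
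\|P'v\|_{\cY^{4\beta-4}}\le1,\qquad|\nabla^jv|\le C|t|^{\beta-j/4}\quad(j\le4).
\end{equation}
We have to bound $v$ in $C^{4+\mu,1+\mu/4}(\{1/2\le\ell\le3/2\})$. Away from $t=0$ this follows from \eqref{slab}. So it is enough to consider the set $\{1/4\le|x|\le2,\ |t|\le1/2\}$.

In the forward case $|v|\le Ct^\beta$ with $\beta>0$. Thus $v$ vanishes at $t=0$, and the bound follows from Proposition~\ref{Sch}~(iii).

In the backward case we choose $\eta\in C_c^\infty(\R^d\setminus\{0\})$ with $\eta=1$ for $1/8\le|x|\le4$. The commutator $[P',\eta]$ has order three, so \eqref{vest} gives
\[
|P'(\eta v)|\le C|t|^{\beta-3/4}\quad\text{for }-1\le t<0.
\]
The right-hand side is integrable, because $\beta>-1/4$. We change the coefficients of $P'$ near $x=0$, outside the support of $\eta$, so that Proposition~\ref{Sch} applies on $\R^d\times[-1,0]$. Part (ii) shows that $\eta v$ is bounded uniformly in $R$. Part (iii) then gives the required bound.
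\end{proof}

\section{Nonlinear estimates near a self-similar solution}
In this section we correct an approximate solution of \eqref{SD} to an exact one. We treat two settings at the same time.

\begin{itemize}
\item[(F)] The forward case, with $d=n$. Here $M$ is a closed oriented $n$-manifold and $K\subset M$ is finite. Each point of $K$ is the center of a chart $\{|x|<2\delta_0\}$. The \textit{model} at such a point is $Z=Z_\alpha$, where $\alpha$ may depend on the point.
\item[(B)] The backward case, with $n=2$ and $d=1$. Here $M$ is a sphere or a torus of revolution, and $K$ is one circular orbit, with a neighborhood $\{|x|<2\delta_0\}\times S^1$. All maps and functions are rotationally symmetric. Near $K$ we identify a map with its meridian $(r,z)$, which is a function of $(x,t)$. The model is $Z(x,t)=(|t|^{1/4}U(|t|^{-1/4}x),x)$.
\end{itemize}

\begin{Lemma}\label{Lmodel}
Each model extends smoothly to $\D$ and is homogeneous of degree one.
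\end{Lemma}

\begin{proof}
Homogeneity is clear. Let $x_0\ne0$. Near $(x_0,0)$ the model is a graph over its cone, in the normal direction in case (F) and in the radial direction in case (B). By \eqref{wdecay} and Proposition~\ref{shrinker}, the graph function $W$ and all its spatial derivatives are $O(|t|)$. Equation \eqref{SD} expresses $\partial_tW$ as a smooth function of $x,W,\dots,\nabla^4W$. By induction, each $\partial_t^i\nabla^jW$ is a smooth function of $x$ and of finitely many spatial derivatives of $W$. So it extends continuously to $t=0$.
\end{proof}

Let $I_T:=I\cap[-T,T]$ and $M_T:=(M\times I_T)\setminus(K\times\{0\})$. We define the norms of $\cX^b(M_T)$ and $\cY^b(M_T)$ as follows. On each set $\{|x|\le\delta_0\}$ we take the weighted norm, and we add the usual H\"older norm on the complement of the sets $\{|x|<\delta_0/2\}$.

\begin{Theorem}\label{Tglue}
In setting {\rm(F)} or {\rm(B)}, let $\tilde F:M_{T_0}\to\R^{n+1}$ be a smooth family of immersions with unit normal $\tilde\nu$. Assume that for some $\gamma\in(0,1]$,
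\begin{itemize}
\item[(a)] near each component of $K$, after a rigid motion, $\tilde F=Z+\cO(\ell^{1+\gamma})$;
\item[(b)] $\tilde F$ satisfies \eqref{SD} at the points of $(M\setminus K)\times\{0\}$.
\end{itemize}
Then there is $b\in(1,1+\gamma)$ with the following property. For every small $T>0$ there is $f\in\cX^b(M_T)$ such that $\tilde F+f\tilde\nu$ is a family of immersions solving \eqref{SD}. We have $\|f\|_{\cX^b(M_T)}\to0$ as $T\to0$. On $M_{T/2}$ the function $f$ is smooth, and $f=\cO(\ell^b)$ near $K$. In case {\rm(F)}, $f$ vanishes at $t=0$.
\end{Theorem}

We first write down the equation for $f$. For $F=\tilde F+f\tilde\nu$ we set
\[
\cN[f]:=\frac{\partial_tF\cdot\nu_F+\Delta_FH_F}{\tilde\nu\cdot\nu_F}=\cN[0]+\cL f+\cQ[f],
\]
where $\cL$ is the linearization at $f=0$. Up to terms of spatial order at most three, $\cL$ equals $\partial_t+\Delta_{\tilde F}^2$.

Near $K$, the expression $\cN[f]-\partial_tf$ is a fixed smooth function $\Psi$ of the derivatives $\partial_t^i\nabla^j\tilde F$ with $4i+j\le5$, and of $\nabla^jf$ with $j\le4$. It is defined as long as $\tilde F$ and $F$ are immersions (with $r>0$ in case (B)) and $\tilde\nu\cdot\nu_F>0$. If we replace $\tilde F$ by $R^{-1}\tilde F(Rx,R^4t)$ and $f$ by $R^{-1}f(Rx,R^4t)$, then $\Psi$ is multiplied by $R^3$. Taking $R=\ell$ at each point, we obtain
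\begin{equation}\label{Psi}
\cN[f]=\partial_tf+\ell^{-3}\Psi(\mathbf j\tilde F,\mathbf jf),
\end{equation}
where
\[
\mathbf j\tilde F:=(\ell^{4i+j-1}\partial_t^i\nabla^j\tilde F)_{4i+j\le5},\qquad\mathbf jf:=(\ell^{j-1}\nabla^jf)_{j\le4}.
\]
By Lemma~\ref{Lmodel}, $\mathbf jZ$ is smooth on $\D$ and homogeneous of degree zero. So $(\mathbf jZ,0)$ ranges over a compact subset of the domain of $\Psi$. Furthermore,
\begin{equation}\label{jets}
\Psi(\mathbf jZ,0)=0,\qquad\mathbf j\tilde F-\mathbf jZ=\cO(\ell^\gamma).
\end{equation}

We number the components of $K$ by $i\ge1$. Let $P_i$ be the linearization at the $i$-th model, that is, the operator $\cL$ with $Z$ in place of $\tilde F$. By \eqref{Psi} it satisfies (H). We fix $b\in(1,1+\gamma)$ such that Theorem~\ref{Tlin} applies to every $P_i$. We abbreviate $\cX:=\cX^b(M_T)$ and $\cY:=\cY^{b-4}(M_T)$.

\begin{Lemma}\label{Lnon}
We have $\|\cN[0]\|_{\cY}\to0$ as $T\to0$. There are $\varepsilon_0,C>0$, independent of small $T$, such that
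\[
\|\cQ[f_1]-\cQ[f_2]\|_{\cY}\le C(\|f_1\|_{\cX}+\|f_2\|_{\cX})\|f_1-f_2\|_{\cX}
\]
whenever $\|f_1\|_{\cX},\|f_2\|_{\cX}\le\varepsilon_0$.
\end{Lemma}

\begin{proof}
By \eqref{Psi} and \eqref{jets}, $\cN[0]=\cO(\ell^{\gamma-3})$. Hence its $\cY^{b-4}$ norm on $\{\ell\le\varepsilon\}$ is at most $C\varepsilon^{1+\gamma-b}$. Outside $\{\ell<\varepsilon/4\}$, the function $\cN[0]$ is smooth, and it vanishes at $t=0$ by (b). So its norm there is at most $C_\varepsilon T^{1-\mu/4}$. This proves the first assertion.

Near $K$ we have $\|\mathbf jf\|_{\cY^0}+\|\mathbf jf\|_{\cY^{b-1}}\le C\|f\|_{\cX}$, because $b>1$ and $\ell$ is bounded. By Taylor's formula,
\[
\cQ[f]=\ell^{-3}\Psi_2(\mathbf j\tilde F,\mathbf jf)[\mathbf jf,\mathbf jf]
\]
with a smooth family of bilinear forms $\Psi_2$. In each term of $\cQ[f_1]-\cQ[f_2]$ we estimate the factor $\mathbf j(f_1-f_2)$ in $\cY^{b-1}$ and the other factors, apart from $\ell^{-3}$, in $\cY^0$. This gives the second assertion near $K$. Away from $K$ the same argument applies without weights.
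\end{proof}

\begin{Lemma}\label{Linv}
For small $T$, the operator $\cL$ has a right inverse $\cG:\cY\to\cX$ whose norm is bounded independently of $T$. In case {\rm(F)}, $\cG g$ vanishes at $t=0$.
\end{Lemma}

\begin{proof}
Let $\delta>0$ be small and $T\le\delta^8$. Near the $i$-th component of $K$ we put
\[
\chi_i:=\chi\Bigl(\frac{2|x|}{\delta^2}\Bigr),\qquad\eta_i:=1-\chi\Bigl(\frac{\log|x|}{\log\delta}\Bigr).
\]
Then $\eta_i=1$ on the support of $\chi_i$, and $\eta_i=0$ for $|x|\ge\delta$. On the supports of $\nabla\chi_i$ and $\nabla\eta_i$, the function $\ell$ is comparable to $|x|$. Hence, with $C$ independent of $\delta$ and $T$,
\begin{equation}\label{cut}
\|\chi_i\|_{\cY^0}+\|\eta_i\|_{\cY^0}\le C,\qquad\|\nabla^j\eta_i\|_{\cY^{-j}}\le\frac C{|\log\delta|}\quad(1\le j\le4).
\end{equation}
Let $\cG_i$ be the right inverse of $P_i$ from Theorem~\ref{Tlin}, composed with the extension \eqref{ext}.

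Let $\chi_0:=1-\sum_{i\ge1}\chi_i$, and choose $\eta_0\in C_c^\infty(M\setminus K)$ equal to one on the support of $\chi_0$. Choose a smooth metric on $M$ which agrees, near the support of $\eta_0$, with the metric induced by $\tilde F(\cdot,0)$. In case (B) we make these choices rotationally symmetric. Let $\Delta_0$ be the Laplacian of this metric, and let $P_0:=\partial_t+\Delta_0^2$. Let $\cG_0g$ be the solution of $P_0u=g$ which vanishes at the left end point of $I_T$. By Proposition~\ref{Sch}~(i), $\cG_0$ is bounded in the usual H\"older norms uniformly in $T$, since $g$ can be continued constantly in time to an interval of length one.

We set $\cG'g:=\sum_{i\ge0}\eta_i\cG_i(\chi_ig)$. Then $\|\cG'\|\le C_\delta$ and
\[
\cL\cG'g-g=\sum_{i\ge0}\bigl((\cL-P_i)\eta_i+[P_i,\eta_i]\bigr)\cG_i(\chi_ig).
\]
For $i\ge1$, the coefficient of $\nabla^j$ in $\cL-P_i$ is $\cO(\ell^{\gamma+j-4})$ by \eqref{jets}, and $\ell\le2\delta$ on the support of $\eta_i$. By \eqref{cut}, the $i$-th term therefore has norm at most
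\[
C\bigl(\delta^\gamma+|\log\delta|^{-1}\bigr)\|g\|_{\cY}.
\]
For $i=0$, the operator in parentheses contains only spatial derivatives. Its coefficients are smooth and supported away from $K$, and those of order four vanish at $t=0$. By \eqref{lower}, this term has norm at most $C_\delta T^{(1-\mu)/4}\|g\|_{\cY}$.

We choose first $\delta$ and then $T$ so small that $\|\cL\cG'-\operatorname{id}\|\le1/2$. Then $\cG:=\cG'(\cL\cG')^{-1}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tglue}]
By Lemmas~\ref{Lnon} and~\ref{Linv}, for small $T$ the map $f\mapsto-\cG(\cN[0]+\cQ[f])$ is a contraction of the closed ball of radius $2\|\cG\|\,\|\cN[0]\|_{\cY}$ in $\cX$. This radius tends to zero with $T$. The fixed point satisfies $\cN[f]=0$, and it vanishes at $t=0$ in case (F).

It remains to prove higher regularity. The equation $\cN[f]=0$ is parabolic, and $f$ is locally of class $C^{4+\mu,1+\mu/4}$. The usual argument with difference quotients and Schauder estimates shows that $f$ is smooth on $M_{T/2}$. In case (F) this includes $t=0$, because the initial value is zero.

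For small $R$ we apply the same argument to $f_R:=R^{-1}f(Rx,R^4t)$ on $\{1/4<\ell<4\}$. There $f_R$ is $O(R^{b-1})$ in $C^{4+\mu,1+\mu/4}$, and the rescaled maps $R^{-1}\tilde F(Rx,R^4t)$ are bounded in every $C^k$. So on compact subsets $f_R$ is bounded in every $C^k$, uniformly in $R$. By the fundamental theorem of calculus applied to $\Psi$, the function $f_R$ solves a linear uniformly parabolic equation. Its coefficients are bounded in every $C^k$, and its source $-R^3\cN[0](Rx,R^4t)$ is $O(R^\gamma)$ in every $C^k$. Proposition~\ref{Sch}~(iii) gives
\[
\|f_R\|_{C^k(\{1/2\le\ell\le2\})}\le C_k(R^{b-1}+R^\gamma)\le2C_kR^{b-1}.
\]
This means that $f=\cO(\ell^b)$.
\end{proof}

\section{Proofs of Theorems~\ref{TB} and~\ref{TC}}
It remains to construct approximate solutions and to check embeddedness. For an immersion $F_0$ we write $\mathbf V[F_0]:=-(\Delta H)\nu$.

\begin{proof}[Proof of Theorem~\ref{TB}]
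We may use the same $\gamma\in(0,1]$ at all conical points. By \eqref{conical} and scaling,
\[
|\nabla^j(\mathbf V[F_0]-\mathbf V[c_\alpha])|\le C_j|x|^{\gamma-3-j}.
\]
In the chart at a conical point we define
\[
\hat F:=Z_\alpha+\bigl(1-\chi(|x|^4/t)\bigr)\bigl(F_0-c_\alpha+t(\mathbf V[F_0]-\mathbf V[c_\alpha])\bigr).
\]
The cutoff factor is smooth on $\D$ and homogeneous of degree zero, and $|x|$ is comparable to $\ell$ on its support. Hence $\hat F=Z_\alpha+\cO(\ell^{1+\gamma})$. By Theorem~\ref{TA}~(i), $\partial_tZ_\alpha(\cdot,0)$ is normal to the cone, so it equals $\mathbf V[c_\alpha]$. Therefore $\hat F=F_0$ and $\partial_t\hat F=\mathbf V[F_0]$ at $t=0$.

Let $\eta$ be a smooth function on $M$ which is supported in the charts and equal to one near $K$. We put
\begin{equation}\label{approx}
\tilde F:=\eta\hat F+(1-\eta)(F_0+t\mathbf V[F_0]).
\end{equation}
This map is an immersion where $\ell$ is small, because $\nabla\tilde F-\nabla Z_\alpha=O(\ell^\gamma)$. Elsewhere it is an immersion for small $t$, because it is $C^1$ close to $F_0$. It satisfies (a) and (b) in setting (F). Theorem~\ref{Tglue} yields $F:=\tilde F+f\tilde\nu$. After halving $T$, this map has properties (i) and (ii).

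We prove (iii). The map $c_\alpha$ is bi-Lipschitz onto its image. The map $\Xi_\alpha$ is an embedding, and $\Xi_\alpha-c_\alpha$ tends to zero at infinity together with its gradient. By this and Theorem~\ref{TA}~(ii), there is $c>0$ such that
\[
|Z_\alpha(x,t)-Z_\alpha(x',t)|\ge c|x-x'|,\qquad Z_\alpha(x,t)\cdot e_{n+1}\ge c\,\ell(x,t).
\]
By (ii), $F$ satisfies the same inequalities with $c/2$ for $|x|,|x'|\le\delta$ and $t\le\delta^4$, if $\delta$ is small. So for small $t>0$, the map $F(\cdot,t)$ is injective on a fixed neighborhood of each conical point. If two conical points have a common vertex and opposite axes, the images of their neighborhoods lie in opposite open half spaces.

Suppose now that $F(p_k,t_k)=F(p_k',t_k)$ with $p_k\ne p_k'$ and $t_k\downarrow0$. Along a subsequence $p_k\to p$ and $p_k'\to p'$, where $F_0(p)=F_0(p')$. By assumption, either $p,p'\in K$ or $p=p'\notin K$. The first case has just been excluded. The second is impossible because $F(\cdot,t)\to F_0$ in $C^1$ near $p$. Hence (iii) holds after decreasing $T$.
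\end{proof}

\begin{proof}[Proof of Theorem~\ref{TC}]
\textit{Step 1: the solution for $t\le0$.} We work in setting (B). We choose a continuous rotationally symmetric map $F_*:M\to\R^3$ which equals $Z(\cdot,0)$ near $K$ and embeds $M\setminus K$ smoothly into $\R^3\setminus\{0\}$. Near the origin its image is the double cone of half-angle $\alpha_*$. If $M$ is a sphere, the two nappes are closed by two disjoint caps. If $M$ is a torus, they are joined by an annulus.

We define $\tilde F$ by \eqref{approx}, with $Z$ and $F_*$ in place of $\hat F$ and $F_0$. Condition (a) holds with $\gamma=1$. Condition (b) holds because $Z$ and $F_*+t\mathbf V[F_*]$ agree at $t=0$, and both have normal velocity $-\Delta H$ there. Theorem~\ref{Tglue} gives a solution $F^-=\tilde F+f\tilde\nu$ for $-T\le t\le0$. We extend it continuously by $F^-=0$ on $K\times\{0\}$.

On a fixed neighborhood of $K$ we have $\tilde F=Z$. The axial component of $Z$ is $x$, and its radial component is at least $c\,\ell$ for some $c>0$. Moreover,
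\[
\ell^{-1}|f\tilde\nu|+|\partial_x(f\tilde\nu)|\le C\|f\|_{\cX^b(M_T)}\to0\quad\text{as }T\to0.
\]
So for small $T$, the meridian of $F^-$ in this neighborhood is a graph over the axis, with positive radius except at $(x,t)=(0,0)$. As $T\to0$, the maps $F^-(\cdot,t)$, $t\in I_T$, converge to $F_*$ uniformly on $M$, and in $C^1$ away from $K$. We argue as at the end of the preceding proof and fix $T$ small. Then $F^-(\cdot,t)$ is an embedding for $t<0$, and $F^-(\cdot,0)$ embeds $M\setminus K$ into $\R^3\setminus\{0\}$.

\textit{Step 2: the solution for $t\ge0$.} Let $M^+$ be obtained from $M\setminus K$ by adding one point at each of its two ends. It consists of two spheres if $M$ is a sphere, and of one sphere if $M$ is a torus. At each new point we use the chart $y=|x|\omega/\cos\alpha_*\in\R^2$, where $\omega\in S^1$ is the angular variable. In this chart, and after a reflection for the lower nappe,
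\[
F^-(\cdot,0)=c_{\alpha_*}\pm f(\cdot,0)\nu_{\alpha_*}.
\]
Since $f=\cO(\ell^b)$, condition \eqref{conical} holds with $\gamma=b-1>0$. Thus $F^-(\cdot,0)$ is an immersion of $M^+$ with two conical points, and it satisfies the assumption of Theorem~\ref{TB}~(iii). Let $F^+$ be the solution given by that theorem.

We decrease $T$, and let $\Gamma_t$ be the image of $F^-(\cdot,t)$ for $-T\le t\le0$ and the image of $F^+(\cdot,t)$ for $0\le t\le T$. Then (i) holds, as does its analogue for the torus. Assertion (iii) follows from $f=\cO(\ell^b)$ for $t<0$, and from Theorem~\ref{TB}~(ii) for $t>0$.

Finally, near a point of $\Gamma_0\setminus\{0\}$ we write $\Gamma_t$ as the graph of a function $u(\cdot,t)$ over the tangent plane. This function is continuous, it is smooth up to $t=0$ from each side, and it solves the same equation on both sides. The equation determines all time derivatives at $t=0$ from $u(\cdot,0)$. Hence the one-sided derivatives agree, and $u$ is smooth across $t=0$. This proves (ii), and the proof of Theorem~\ref{TC} is complete.
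\end{proof}

\begin{thebibliography}{99}

\bibitem{AIC} S.~Angenent, T.~Ilmanen and D.~L.~Chopp, \textit{A computed example of nonuniqueness of mean curvature flow in $\R^3$}, Comm. Partial Differential Equations \textbf{20} (1995).

\bibitem{AG} T.~Asai and Y.~Giga, \textit{On self-similar solutions to the surface diffusion flow equations with contact angle boundary conditions}, Interfaces Free Bound. \textbf{16} (2014).

\bibitem{AK} T.~Asai and Y.~Kohsaka, \textit{Existence of self-similar solutions for the surface diffusion flow with nonlinear boundary conditions in the half space}, arXiv:2505.19391.

\bibitem{BBW} A.~J.~Bernoff, A.~L.~Bertozzi and T.~P.~Witelski, \textit{Axisymmetric surface diffusion: dynamics and stability of self-similar pinchoff}, J. Stat. Phys. \textbf{93} (1998).

\bibitem{CDS} O.~Chodosh, J.~M.~Daniels-Holgate and F.~Schulze, \textit{Mean curvature flow from conical singularities}, arXiv:2312.00759.

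\bibitem{Co} W.~A.~Coppel, \textit{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.

\bibitem{DY} H.~Du and N.~K.~Yip, \textit{Stability of self-similar solutions to geometric flows}, Interfaces Free Bound. \textbf{25} (2023).

\bibitem{EMS} J.~Escher, U.~F.~Mayer and G.~Simonett, \textit{The surface diffusion flow for immersed hypersurfaces}, SIAM J. Math. Anal. \textbf{29} (1998).

\bibitem{Fr} A.~Friedman, \textit{Partial Differential Equations of Parabolic Type}, Prentice-Hall, 1964.

\bibitem{GS} P.~Gianniotis and F.~Schulze, \textit{Ricci flow from spaces with isolated conical singularities}, arXiv:1610.09753.

\bibitem{GGK} Y.~Giga, M.~G\"o{\ss}wein and S.~Katayama, \textit{Large time behavior of exponential surface diffusion flows on $\R$}, arXiv preprint, November 2024.

\bibitem{GK1} Y.~Giga and S.~Katayama, \textit{Remarks on graph-like forward self-similar solutions to the surface diffusion flow equations}, arXiv:2506.22731.

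\bibitem{GK2} Y.~Giga and S.~Katayama, \textit{Asymptotically self-similar graph-like solutions to a multi-dimensional surface diffusion flow equation under contact angle and no-flux boundary conditions}, arXiv:2602.12619.

\bibitem{JS} H.~Jia and V.~\v{S}ver\'ak, \textit{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. \textbf{268} (2015).

\bibitem{KL} H.~Koch and T.~Lamm, \textit{Geometric flows with rough initial data}, Asian J. Math. \textbf{16} (2012).

\bibitem{LE} C.~Lamstaes and J.~Eggers, \textit{Blunting of conical tips by surface diffusion}, Phys. Rev. E \textbf{87} (2013), 062408.

\bibitem{LSS} J.~LeCrone, Y.~Shao and G.~Simonett, \textit{The surface diffusion and the Willmore flow for uniformly regular hypersurfaces}, Discrete Contin. Dyn. Syst. Ser. S \textbf{13} (2020).

\bibitem{LM} R.~B.~Lockhart and R.~C.~McOwen, \textit{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{12} (1985).

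\bibitem{Mu} W.~W.~Mullins, \textit{Theory of thermal grooving}, J. Appl. Phys. \textbf{28} (1957).

\bibitem{NM} F.~A.~Nichols and W.~W.~Mullins, \textit{Morphological changes of a surface of revolution due to capillarity-induced surface diffusion}, J. Appl. Phys. \textbf{36} (1965).

\bibitem{RW} P.~Rybka and G.~Wheeler, \textit{A classification of solitons for the surface diffusion flow of entire graphs}, arXiv:2407.13250.

\bibitem{Sol} V.~A.~Solonnikov, \textit{On boundary value problems for linear parabolic systems of differential equations of general form}, Trudy Mat. Inst. Steklov. \textbf{83} (1965).

\bibitem{W} G.~Wheeler, \textit{Pinchoff by surface diffusion}, arXiv:2608.21882, version of 20 November 2026.

\bibitem{WMVD} H.~Wong, M.~J.~Miksis, P.~W.~Voorhees and S.~H.~Davis, \textit{Universal pinch off of rods by capillarity-driven surface diffusion}, Scripta Mater. \textbf{39} (1998).

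\end{thebibliography}

\end{document}
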